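\documentclass[12pt]{article}

\usepackage{amsmath}
\usepackage{theorem}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{a4wide}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\newenvironment{pf}{\noindent{\bf Proof.}}{\hbox{}\hfill $\Box$\medskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\Res}{Res}

\begin{document}

\title{Small isomorphisms and the recognition of nilpotent Lie algebras
over $\Q$ and $\Z$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two isomorphic $n$-dimensional algebras over $\Q$, with structure
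constants of height at most $H$, have an isomorphism of height at most
$H^{C(n)}$. This follows from a polynomial bound for the least rational point
on a torsor under any linear algebraic group. Over $\Z$ no such bound exists,
but we show that every isomorphism is a composite of small isomorphisms between
algebras with small structure constants. Hence isomorphism of Lie rings of
finite rank, and of finitely generated torsion-free nilpotent groups, can be
decided in exponential space, and in linear space when the rank is fixed.
\end{abstract}

\section{Introduction}

Nilpotent Lie algebras have been listed up to dimension $6$ over every field
(\cite{graaf}, \cite{cgs}), and in dimension $7$ over algebraically closed
fields and over $\R$ (\cite{gong}). The list of W. de Graaf \cite{graaf} comes
with a recognition procedure, which identifies a given algebra and produces an
isomorphism. Over $\Q$ this involves arithmetic already in dimension $6$,
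where one has to know whether a certain number is a square. In large dimensions
there is no list to start from, and a Gr\"obner basis only decides isomorphism
over the algebraic closure. \par
Over a finite field, isomorphism can now be tested in time polynomial in the
number of elements of the algebra (\cite{poly}, \cite{zwz}). Over $\Q$ the
problem is decidable by the work of R. Sarkisyan (\cite{sark}), together with
the Hasse principle. Over $\Z$, and for finitely generated nilpotent groups, it
is decidable by the work of F. Grunewald and D. Segal (\cite{gs}); see
\cite{gqss} for recent work on tensors over $\Z$. As far as we know, in neither
case has a general bound been given for the running time or for the size of an
isomorphism. For quadratic forms such search bounds are a classical subject
(\cite{cassels}, \cite{masser}), and the polynomial bound for integral
equivalence conjectured by D. Masser was proved by H. Li and G. Margulis
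(\cite{lm}). \par
Here we obtain bounds in all dimensions. They hold for arbitrary bilinear
products, so in particular for nilpotent Lie algebras. The height of a reduced
fraction $a/b$ is $\max(|a|,|b|)$, and the height of a matrix is the largest
height of an entry. Throughout, $H\geq 2$.

\begin{thm}\label{thmQ}
For every $n$ there is a constant $C(n)$ with the following property. If two
$n$-dimensional algebras over $\Q$ with structure constants of height at most
$H$ are isomorphic, then they have an isomorphism of height at most $H^{C(n)}$.
\end{thm}

Over $\Z$ this fails already for nilpotent Lie rings of rank $6$. The following
takes its place.

\begin{thm}\label{thmZ}
There is an absolute constant $c$ with the following property. Let $L,L'$ be
algebras on $\Z^n$ with structure constants of height at most $H$, and set
$B=H^{2^{cn^2}}$. Then every isomorphism $L\to L'$ is a composite
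$$L=L_0\to L_1\to\cdots\to L_k=L'$$
of isomorphisms of algebras on $\Z^n$, in which all structure constants, all
the matrices and all their inverses have height at most $B$.
\end{thm}

For the next theorem, a torsion-free nilpotent group with Mal'cev basis
$g_1,\ldots,g_n$ is given by the structure constants of its rational Lie algebra
relative to $\log g_1,\ldots,\log g_n$. As before, $H$ bounds the heights of
the input.

\begin{thm}\label{thmalg}
\begin{enumerate}
\item[(a)] Isomorphism of algebras on $\Z^n$ can be decided in space
$2^{O(n^2)}\log H$. Isomorphic algebras have an isomorphism of height at most
$\exp(H^{2^{O(n^2)}})$, and their automorphism groups are generated by matrices
satisfying the same bound.
\item[(b)] Isomorphism of finitely generated torsion-free nilpotent groups of
Hirsch length $n$ can be decided in space $2^{n^{O(1)}}\log H$.
\item[(c)] For fixed $n$, isomorphism of $n$-dimensional algebras over $\Q$ is
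in {\rm NP}. It can be decided in deterministic polynomial time, given a bounded
number of $S$-unit computations in number fields of bounded degree.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{thmQ} splits the automorphism group into tori and a
simply connected part, by a flasque resolution in the sense of J.-L.
Colliot-Th\'el\`ene (\cite{ct}). For the tori Minkowski's theorem turns out to
be enough. For the simply connected part we use a uniform spectral gap. The
idea of getting small elements from a spectral gap is taken from \cite{lm} and
from A. Mohammadi, A. Salehi Golsefidy and F. Thilmany (\cite{mst}), whose
diameter bound is the closest precursor of that step. An ultraproduct keeps
track of the constants, in the manner of \cite{dries}. For Theorem \ref{thmZ}
we join an isomorphism to a small real one by a path, and push the path away
from lattices with short vectors. This adapts an idea of D. Kazhdan and
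G. Margulis (\cite{km}), in the form used by T. Gelander (\cite{gelander}).
Related polynomial estimates in reduction theory, for reductive groups, are
due to C. Daw and M. Orr (\cite{daworr}). \par
Section \ref{sec_facts} states the results that we quote. Sections
\ref{sec_mult} to \ref{sec_Q} prove Theorem \ref{thmQ}. Sections
\ref{sec_short} and \ref{sec_Z}, which do not depend on them, prove Theorem
\ref{thmZ}. The algorithms are in Section \ref{sec_rec}, and Section
\ref{sec_exa} has the example of rank $6$. Section \ref{sec_comm} discusses
the scope of the results.

\section{Notation and useful facts}\label{sec_facts}

Ground fields have characteristic $0$, and torsors are right torsors. We
identify an algebra with its tensor $v$ of structure constants, and set
$(gv)(x,y)=g\,v(g^{-1}x,g^{-1}y)$. The isomorphisms from $v$ to $w$ are the
$g\in\GL_n$ with $gv=w$. They are defined by equations of degree $2$, and if
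they exist over the algebraic closure then they form a torsor under the
automorphism group of $v$. \par
A torus is {\em quasi-trivial} if it is a product of tori
$\Res_{k'/k}\mathbb{G}_m$. Such a torus is open in an affine space, and all its
torsors are trivial. Let $F$ be a torus that is split by a finite Galois
extension with group $\Delta$, and let $M$ be its lattice of cocharacters. Then
$F$ is {\em flasque} if
\begin{equation}\label{eq_flasque}
H^1(\Delta',M)=0 \text{ for all subgroups $\Delta'$ of $\Delta$.}
\end{equation}
This is preserved by field extensions. Over a real closed field a flasque
torus is quasi-trivial. Indeed, a lattice for a group of order $2$ is a sum of
trivial, regular and sign lattices, and (\ref{eq_flasque}) excludes the last.
\par
We use the following known results.

\begin{enumerate}
\item[(F1)] (\cite{ct}, Section 3.) For a connected reductive group $G$ there
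is a central extension $1\to F\to \widetilde{G}\to G\to 1$, where $F$ is a
flasque torus, the derived group $\widetilde{G}'$ is semisimple and simply
connected, and $\widetilde{G}/\widetilde{G}'$ is a quasi-trivial torus. For a
$G$-torsor $Y$ over $k$ we write $\partial Y\in H^2(k,F)$ for the obstruction
to lifting $Y$ to a $\widetilde{G}$-torsor.
\item[(F2)] Let $G$ be semisimple and simply connected over $\Q$. A $G$-torsor
with a real point has a rational point (Kneser, Harder, Chernousov; \cite{pr},
Chapter 6). The Tamagawa number of $G$ is $1$ (\cite{kottwitz}, together with
the previous statement).
\item[(F3)] (\cite{guo}.) A torsor under a reductive group scheme over a
valuation ring is trivial if it is trivial over the field of fractions.
\item[(F4)] Let $G$ be absolutely almost simple and simply connected over a
number field $k$. Let $w$ be a place with $k_w=\Q_p$, at which $G$ is the
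generic fibre of a split semisimple group scheme $\mathcal{G}$ over $\Z_p$. Set
$a=\alpha^\vee(p^r)$, where $\alpha^\vee$ is a coroot of $\mathcal{G}$ and
$r\geq 1$. Give $G(k)\backslash G(\A_k)$ its invariant probability measure.
Then for real $\mathcal{G}(\Z_p)$-invariant $L^2$-functions $\phi,\psi$ we have
$$\Bigl|\langle a\phi,\psi\rangle-\int\phi\int\psi\Bigr|\leq
\kappa\, p^{-\delta r}\|\phi\|_2\|\psi\|_2,$$
where $\kappa,\delta>0$ depend only on the root system. (By strong
approximation the $G(k_w)$-invariant functions are constant. In rank at least
$2$ the bound then follows from \cite{oh}, Theorem 1.1. In rank $1$ it follows
from \cite{gj} and the Jacquet-Langlands correspondence. See also \cite{cou}
and \cite{emmv}, Section 4.)
\item[(F5)] (\cite{basuroy}.) Let a subset of $\R^k$ be defined by $s$
polynomial equations of degree at most $d\geq 2$, with integer coefficients of
height at most $H$. Then each of its connected components has a point of norm
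at most $(sH)^{d^{O(k)}}$.
\item[(F6)] (\cite{mostow}.) A real algebraic group acting completely reducibly
on $\R^n$ is closed under taking adjoints, relative to some inner product.
\end{enumerate}

\section{Multiplicative equations}\label{sec_mult}

Fix a finite group $\Delta$, a $\Delta$-lattice $M$ satisfying
(\ref{eq_flasque}), and a basis of $M$. Let $k/\Q$ be a Galois extension with
group $\Delta$ and discriminant $d_k$. By $h$ we denote the absolute
logarithmic Weil height. For a cochain with values in $M\otimes k^*$ we take the
maximum of $h$ over all coordinates of all values.

\begin{lem}\label{lem_mult}
Every coboundary $b\in B^2(\Delta,M\otimes k^*)$ is of the form $\dd a'$ with
$h(a')=O(h(b)+\log|d_k|)$. The implied constant depends only on $\Delta$ and
$M$.
\end{lem}

\begin{pf}
For a prime $p$ let $D_p$ be the free abelian group on the places of $k$ above
$p$. Let $D_\infty$ be the real vector space on the infinite places, and
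$D=\bigoplus_v D_v$. Let $\lambda_w$ be the logarithm of the order of the
residue field if $w$ is finite, and $\lambda_w=1$ otherwise. For $e\in D$ set
$$\|e\|=\sum_w\lambda_w|e_w|,\qquad \deg e=\sum_w \lambda_we_w.$$
We extend the norm to cochains with values in $M\otimes D$ by summing over all
coordinates. For $x\in k^*$ let $\dv x\in D$ have coordinates
$-\lambda_w^{-1}\log|x|_w$, where the absolute values are normalised by the
product formula. Then $\deg\dv x=0$ and $\|\dv x\|=2|\Delta|h(x)$. \par
Let $\iota\in D_\infty$ be the invariant element of degree $1$, and
$t=\frac12\log|d_k|$. If $\deg e=0$, then by Minkowski's theorem there is an
$x\in k^*$ such that $\dv x-e+t\iota$ has nonnegative coordinates. This element
has degree $t$, hence norm $t$. So
\begin{equation}\label{eq_mink}
\|e-\dv x\|\leq \log|d_k|.
\end{equation}
By Shapiro's lemma and (\ref{eq_flasque}) we have $H^1(\Delta,M\otimes D_v)=0$
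for all $v$. On $C^1(\Delta,M\otimes D_v)$ the map $\dd$ has a free image, so it
has a linear section over its image. Hence every $1$-cochain $u$ can be written
$u=\dd e+r$ with $\|r\|=O(\|\dd u\|)$. The constant is independent of $k$ and
$v$, because only finitely many permutation modules $D_v$ occur, and
$\lambda_w$ is the same for all $w$ above $v$. \par
Now let $b=\dd a$. Summing over $v$ we get
$$\dv a=\dd e+r,\qquad e\in M\otimes D,\qquad \|r\|=O(h(b)).$$
Write $e=e_0+\mu\otimes\iota$, where $\mu\in M\otimes\R$ and the coordinates of
$e_0$ have degree $0$. Taking degrees gives $\dd\mu=-\deg r$, so that
$\|\dd\mu\otimes\iota\|=O(h(b))$. By (\ref{eq_mink}) there is a
$y\in M\otimes k^*$ with $\|e_0-\dv y\|=O(\log|d_k|)$. Set $a'=a(\dd y)^{-1}$.
Then $\dd a'=b$, and
$\dv a'=\dd(e_0-\dv y)+\dd\mu\otimes\iota+r$ has the required size.
\end{pf}

\section{The field of small numbers}\label{sec_small}

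Fix a sequence of real numbers $H_i\geq 2$ and a nonprincipal ultrafilter on
the set of indices. ``Almost all $i$'' refers to this ultrafilter. We call a
sequence of positive numbers $t_i$ {\em small} if there is a $c$ such that
$t_i\leq H_i^c$ for almost all $i$. Let $E\subset {}^*\R$ be the ultrapowers of
$\Q$ and $\R$. The sequences of rational numbers of small height form a subfield
$K$ of $E$. Let $R$ be the algebraic closure of $K$ in ${}^*\R$; it is real
closed.

\begin{lem}\label{lem_K}
The field $K$ is algebraically closed in $E$, and dense in $R$. The elements of
$R$ have small absolute value.
\end{lem}

\begin{pf}
A nonzero element that is algebraic over $K$ is a root of a polynomial of fixed
degree with small integer coefficients, and with nonzero constant term. So both
it and its inverse have small absolute value. If it lies in $E$, then its
numerator and denominator divide nonzero coefficients, so it lies in $K$. Let
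$\alpha<\beta$ in $R$. There is a small integer $N>1/(\beta-\alpha)$. A fraction
with denominator $N$ between $\alpha$ and $\beta$ has small height.
\end{pf}

\begin{lem}\label{lem_H2}
If $F$ is a flasque torus over $K$, then $H^2(K,F)\to H^2(E,F)$ is injective.
\end{lem}

\begin{pf}
Represent a class in the kernel by $b\in Z^2(\Delta,M\otimes k^*)$, where
$k=K(\theta)$ is a finite Galois extension of $K$ that splits $F$, with group
$\Delta$. After scaling $\theta$, its minimal polynomial has small integer
coefficients. By Lemma \ref{lem_K}, $kE=k\otimes_KE$ is a field. It is the
ultraproduct of Galois number fields $k_i$ with group $\Delta$ and small
discriminant. An element $x=(x_i)$ of $kE$ lies in $k$ if and only if
$e^{h(x_i)}$ is small. (For the ``if'' part note that the traces of the
$x\theta^j$ then lie in $K$.) \par
By Hilbert's Theorem 90, inflation $H^2(\Delta,F(kE))\to H^2(E,F)$ is
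injective. So $b_i$ is a coboundary for almost all $i$. By Lemma \ref{lem_mult},
$b$ is the coboundary of a cochain with values in $M\otimes k^*$.
\end{pf}

\section{Simply connected groups}\label{sec_sc}

For $g\in\GL_m(\A)$, where $\A$ is the ring of adeles of $\Q$, set
$$\|g\|=\prod_v\max(\|g_v\|_v,\|g_v^{-1}\|_v).$$
Here the factors are operator norms, relative to $\Z_p^m$ and to the standard
inner product. We call $\|g\|$ the {\em size} of $g$. It is submultiplicative,
and the height of a rational matrix is at most its size.

\begin{lem}\label{lem_sc}
Let $G$ be semisimple and simply connected over $K$, and let $X$ be a $G$-torsor
with $X(R)\neq\emptyset$. Then $X(K)\neq\emptyset$.
\end{lem}

\begin{pf}
The group $G$ is a direct product of groups $\Res_{K'/K}G_1$ with $G_1$
absolutely almost simple, and $X$ decomposes accordingly. So we may assume that
there is one factor. Embed $G$ in $\GL_m$. Since $H^1(K,\GL_m)$ is trivial, we
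can view $X$ as a closed subvariety of $\GL_m$, on which $G$ acts by right
multiplication. Let $K(\theta)$, with $\theta\neq 0$, be a finite extension that
splits $G$. We may assume that the minimal polynomial $f$ of $\theta$ has small
integer coefficients. \par
There is a finitely generated subring $A$ of $K$ over which $G$ is a closed
semisimple subgroup scheme of $\GL_m$, and $X$ is a closed subscheme and a
$G$-torsor. Let $N=(N_i)$ be a small positive integer that is divisible by the
denominators of a set of generators of $A$, and by the discriminant of $f$. As
$A$ is finitely presented, the inclusion $A\to E$ comes from homomorphisms
$A\to\Z[1/N_i]$. These give groups $G_i$ and torsors $X_i$ over $\Z[1/N_i]$.
\par
For almost all $i$ the following hold. Over $\Q$, the group $G_i$ is obtained by
restriction of scalars from an absolutely almost simple, simply connected group
over a number field (because $K'\otimes_KE$ is a field). It splits over every
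extension of $\Q$ in which $f_i$ has a root. Its Lie algebra has a basis of
small height. Finally, $X_i$ has a real point of small size, by Lemma
\ref{lem_K}. By (F2) there is then an $x_0\in X_i(\Q)$, about whose height we
know nothing. We replace it by a small point in four steps. \par
\medskip
{\em Step 1: $X_i$ has an adelic point $x$ of small size.} Let $c_i\geq 0$ be
the least integer such that for every prime $p$ there is an $x_p\in X_i(\Q_p)$
with $N_i^{c_i}x_p^{\pm1}$ integral. It exists: for $p\nmid N_i$ Lang's theorem
and Hensel's lemma give a point of $X_i(\Z_p)$, and for the other primes we can
use $x_0$. Choose a prime $p_i$ at which the value $c_i$ is needed. Let $O$ be
the ring obtained from the ultraproduct of the $\Z_{p_i}$ by inverting the
single element $N$. It is a valuation ring containing $A$, and $X$ has a point
over its field of fractions. By (F3), $X(O)\neq\emptyset$. This says that there
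is a $c$ with $c_i\leq c$ for almost all $i$. So the finite places contribute at
most $N_i^c$ to the size of $x$. From now on we omit the index $i$. \par
\medskip
{\em Step 2: a lower bound for a volume.} Let $\Omega=\prod_v\Omega_v$, where
$\Omega_p=G(\Q_p)\cap\GL_m(\Z_p)$, and $\Omega_\infty$ consists of the elements
of $G(\R)$ of size at most $2$. Let $\g_\Z$ be the lattice of integer matrices
in the Lie algebra of $G$. Let $\omega$ be the invariant form of top degree with
value $1$ on a basis of $\g_\Z$. The Tamagawa measure is
$\mu=\prod_v|\omega|_v$. We claim that $1/\mu(\Omega)$ is small. \par
For $p\nmid N$ the measure of $\Omega_p$ is $p^{-\dim G}|G(\mathbb{F}_p)|$. By
the order formula for semisimple groups this is at least $(1-p^{-2})^m$, so the
product over these primes is at least $\zeta(2)^{-m}$. For $p\mid N$ the group
$\Omega_p$ contains $\exp(p^2\g_\Z\otimes\Z_p)$, which has measure
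$p^{-2\dim G}$. Finally, $\Omega_\infty$ contains the exponential of a ball in
the Lie algebra whose radius depends only on $m$. So its measure is at least
$c_m/\covol(\g_\Z)$ with $c_m>0$. This covolume is small, and the claim follows.
\par
\medskip
{\em Step 3: there is a small prime $p\nmid N$ such that $G$ splits over
$\Q_p$.} For integers $t$ the numbers $f(f(0)Nt)/f(0)$ are integers congruent to
$1$ modulo $N$. For some $t$ with $1\leq t\leq 3\deg f+1$ the value is not $0$
or $\pm1$. Let $p$ be a prime factor of this value. Then $p$ is small,
$p\nmid N$, and $f$ has a simple root modulo $p$. So $f$ has a root in $\Q_p$.
The semisimple group scheme $G$ over $\Z_p$ has a split generic fibre, and hence
is split. \par
\medskip
{\em Step 4: mixing.} Set $g=x_0^{-1}x\in G(\A)$. By (F2), $\mu$ induces a
probability measure on $G(\Q)\backslash G(\A)$. Let $\mu_1,\mu_2$ be the measures
of the images of $\Omega$ and $g\Omega$ in this space. The fibres of the
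projection on $g\Omega$ have at most
$|G(\Q)\cap g\Omega\Omega^{-1}g^{-1}|$ elements. Conjugation by $x_0$ maps this
set into $\GL_m(\Q)\cap x\Omega\Omega^{-1}x^{-1}$, which consists of matrices of
small height. So its cardinality is small. By Step 2, $1/\mu_2$ is small, and in
the same way so is $1/\mu_1$. \par
Let $r\geq 1$ be minimal with $\kappa p^{-\delta r}<\mu_1\mu_2$. As $p$ is small,
$p^r$ is small. Take $a=\alpha^\vee(p^r)$ in one simple factor of $G(\Q_p)$. The
cocharacter $\alpha^\vee$ is diagonalisable over $\Z_p$, and its weights are
those of an $m$-dimensional $\mathfrak{sl}_2$-module. So $\|a\|\leq p^{rm}$.
Apply (F4) to the characteristic functions of the two images. It shows that the
images of $\Omega a$ and $g\Omega$ meet. So $\gamma\omega_1a=g\omega_2$ for some
$\gamma\in G(\Q)$ and $\omega_1,\omega_2\in\Omega$. Then
$$x_0\gamma=x\,\omega_2\,a^{-1}\omega_1^{-1}$$
is a rational point of small size. These points define an element of $X(K)$.
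\end{pf}

\section{Isomorphisms over $\Q$}\label{sec_Q}

For $k=\Q$ the next lemma is known (\cite{borovoi}, \cite{ct}). We need it also
for the field of small numbers.

\begin{lem}\label{lem_crit}
Let $(k,k_\infty)$ be $(K,R)$ or $(\Q,\R)$. Let $Y$ be a torsor under a connected
reductive group $G$ over $k$. Then $Y(k)\neq\emptyset$ if and only if
$Y(k_\infty)\neq\emptyset$ and $\partial Y=0$.
\end{lem}

\begin{pf}
The conditions are clearly necessary. If $\partial Y=0$, then $Y$ lifts to a
$\widetilde{G}$-torsor $\widetilde{Y}$. The fibres of $\widetilde{Y}\to Y$ are
$F$-torsors, and $F$ is quasi-trivial over $k_\infty$. Hence
$\widetilde{Y}(k_\infty)\neq\emptyset$. The quotient
$P=\widetilde{Y}/\widetilde{G}'$ is a torsor under a quasi-trivial torus, so it
is open in an affine space over $k$. The map $\widetilde{Y}\to P$ is smooth, so
the image of $\widetilde{Y}(k_\infty)$ is open in $P(k_\infty)$. Since $k$ is
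dense in $k_\infty$, this image contains a $k$-point. The fibre over that point
is a $\widetilde{G}'$-torsor with a point over $k_\infty$. It has a $k$-point,
by Lemma \ref{lem_sc} or by (F2).
\end{pf}

Theorem \ref{thmQ} is the case $d=2$ of the following.

\begin{thm}\label{thmtorsor}
For all $n,d$ there is a constant $C$ with the following property. Let
$X\subset\GL_n$ be defined by polynomials of degree at most $d$ with rational
coefficients of height at most $H$. Suppose that $X(\overline{\Q})$ is a coset
of a subgroup of $\GL_n(\overline{\Q})$. If $X$ has a rational point, then it has
one of height at most $H^C$.
\end{thm}

\begin{pf}
Suppose not. Then there are $X_i$, $H_i$ satisfying the hypotheses, such that
$X_i$ has rational points, but none of height at most $H_i^i$. We may assume that
the equations of $X_i$ are linearly independent, so that their number is bounded.
Form the fields $K\subset E$ of Section \ref{sec_small}. The equations define a
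variety $X$ over $K$, with $X(E)\neq\emptyset$ and $X(K)=\emptyset$. Over the
ultrapower of $\overline{\Q}$, which is algebraically closed, the points of $X$
form a coset. So $X$ is a torsor under the linear algebraic $K$-group
$G=X^{-1}X$. \par
The scheme $X/G^0$ is finite over $K$. By Lemma \ref{lem_K} the image in it of a
point of $X(E)$ is defined over $K$. We replace $X$ by the fibre over this image,
and so may assume that $G$ is connected. Let $U$ be the unipotent radical of $G$.
Then $Y=X/U$ is a torsor under the reductive group $G/U$, and it has a point over
$E$. Hence $\partial Y=0$, by Lemma \ref{lem_H2}. Also $Y$ has a point over
${}^*\R$, and therefore over the real closed subfield $R$. By Lemma
\ref{lem_crit}, $Y$ has a $K$-point. The fibre of $X$ over it is a $U$-torsor,
and so is trivial. This contradicts $X(K)=\emptyset$.
\end{pf}

\section{Avoiding short vectors}\label{sec_short}

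In this section $\R^n$ carries an inner product, and matrices have the
corresponding Frobenius norm. Let $\mathcal{M}$ be the identity component of a
real algebraic group that is closed under adjoints. Let $\m$ be its Lie algebra,
$\s=[\m,\m]$, and $\mathcal{S}$ the connected subgroup with Lie algebra $\s$. Let
$\Theta\subset\m$ be a discrete additive subgroup such that every product of
elements of $\Theta$ has integral trace. Set $\varepsilon=1/(4n)$. For
$g\in\mathcal{M}$ let $\rho(g)$ be the minimum of $\varepsilon$ and the norms of
the nonzero elements of $g\Theta g^{-1}$.

\begin{lem}\label{lem_push}
Let $(g_t)_{0\leq t\leq 1}$ be a path in $\mathcal{M}$. Then $g_0$ and $g_1$ are
joined by a path that lies in $\bigcup_t\mathcal{S}g_t$, and on which
$\rho\geq\min(\rho(g_0),\rho(g_1))$.
\end{lem}

\begin{pf}
Take an Iwasawa decomposition $\s=\mathfrak{k}+\mathfrak{a}+\mathfrak{n}$, with
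$\mathfrak{k}$ skew-adjoint and $\mathfrak{a}$ self-adjoint. Fix
$\xi_0\in\mathfrak{a}$ on which all positive roots are at least $2$. The root
spaces are orthogonal, so $\langle[\xi_0,y],y\rangle\geq 2\|y\|^2$ for
$y\in\mathfrak{n}$. \par
Let $g\in\mathcal{M}$, and consider the finitely many elements of
$g\Theta g^{-1}$ of norm at most $2\varepsilon$. Any product of them has an
integral trace of absolute value less than $1$, so has trace $0$. Hence the
associative algebra without unit that they generate consists of nilpotent
matrices. So they generate a Lie subalgebra of nilpotent matrices in $\m$. Such a
subalgebra lies in $\s$, and is conjugate under $\mathcal{S}$ to a subalgebra of
$\mathfrak{n}$. By the Iwasawa decomposition of $\mathcal{S}$ the conjugating
element can be taken orthogonal. We get a $\xi\in\s$ with $\|\xi\|=\|\xi_0\|$ and
$\langle[\xi,y],y\rangle\geq 2\|y\|^2$ for all these elements $y$. \par
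By continuity, the same $\xi$ satisfies
\begin{equation}\label{eq_expand}
\langle[\xi,y],y\rangle\geq\|y\|^2 \text{ for all $y\in g'\Theta g'^{-1}$ with
$\|y\|\leq\varepsilon$,}
\end{equation}
for every $g'$ near $g$. This condition is convex in $\xi$. So a partition of
unity gives a bounded smooth map $\xi:\mathcal{M}\to\s$ such that $\xi(g')$
satisfies (\ref{eq_expand}) for every $g'\in\mathcal{M}$. \par
Let $\Phi_\tau$ be the flow of $\dot g=\xi(g)g$. It is complete, as $\xi$ is
bounded, and it preserves the cosets $\mathcal{S}g$. Along it an element
$y\in g\Theta g^{-1}$ moves according to $\dot y=[\xi(g),y]$. By
(\ref{eq_expand}), $\log\|y\|$ grows at rate at least $1$ whenever
$0<\|y\|\leq\varepsilon$. Hence
$$\rho(\Phi_\tau(g))\geq\min(\varepsilon,e^\tau\rho(g))\text{ for $\tau\geq 0$.}$$
The function $\rho$ is bounded away from $0$ on the given path. So for large
$\tau$ we have $\rho(\Phi_\tau(g_t))=\varepsilon$ for all $t$. Now follow the flow
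from $g_0$ to $\Phi_\tau(g_0)$, then the path $\Phi_\tau(g_t)$, and then the flow
backwards to $g_1$.
\end{pf}

\section{Isomorphisms over $\Z$}\label{sec_Z}

Here we prove Theorem \ref{thmZ}. We call a positive number {\em moderate} if it
is at most $H^{2^{O(n^2)}}$, with an absolute implied constant. This property
survives raising to a power $n^{O(1)}$ and multiplying by $2^{n^{O(1)}}$. An
invertible matrix is moderate if it and its inverse have moderate norm. A lattice
in $\R^n$ is moderate if it is $b\Z^n$ with $b$ moderate. \par
We use two consequences of Minkowski's theorems, for lattices of rank at most
$n^2$ in which the inverse of the length of a shortest vector is moderate. The
inverse of the covolume of every sublattice, in its span, is moderate. If the
covolume of the lattice is moderate as well, then it has a basis of vectors of
moderate length; for a lattice in $\R^n$ this means that it is moderate. \par
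Let $v,w$ be the tensors of $L,L'$, and let $\gamma\in\GL_n(\Z)$ with
$\gamma v=w$.

\subsection{A flag}

Let $\g$ be the Lie algebra of derivations of $v$ over $\Q$. Let $J$ be the
radical of the unital associative algebra generated by $\g$; it is the kernel of
the trace form on that algebra. The subspaces $J^j\Q^n$ form a flag, on whose
quotients $\g$ acts completely reducibly. All these spaces are found by linear
algebra, so they have bases of moderate height. By the Hermite normal form, a
moderate element of $\GL_n(\Z)$ moves the flag to a flag of coordinate subspaces.
We apply such a matrix to $v$, and likewise one to $w$. They are the first and
last steps of our composite. \par
After this change every real $g$ with $gv=v$ or $gv=w$ is block triangular, as it
respects the flags. We write $\bar g$ for its block diagonal part. Let $G$ be the
identity component of the real automorphism group of $v$. Let
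$\mathcal{M}=\{\bar g\mid g\in G\}$, with Lie algebra $\m$. The kernel of
$G\to\mathcal{M}$ is the group of real points of a unipotent algebraic group, and
so is connected. The group $\mathcal{M}$ is the identity component of a real
algebraic group that acts completely reducibly.

\subsection{Two real points}

By (F5), applied to the pairs $(g,g^{-1})$, the connected component of $\gamma$
in $\{g\in\GL_n(\R)\mid gv=w\}$ contains a moderate matrix $u$. Then
$$\gamma=uh\text{ with $h\in G$},\qquad h\Z^n=u^{-1}\Z^n,\qquad
\bar h\Z^n=\bar u^{-1}\Z^n.$$
So the lattices $h\Z^n$ and $\bar h\Z^n$ are moderate, although $h$ may be huge.
\par
By (F6) there is a $q\in\GL_n(\R)$ such that $q\m q^{-1}$ is closed under
transposition. This condition is given by equations of degree $4$ in
$(q,q^{-1})$, with coefficients of moderate height. By (F5) we can take $q$
moderate. We use the inner product pulled back by $q$. This changes all lengths
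by moderate factors only. \par
Let $\Theta$ be the lattice of integer matrices in $\m$. It spans $\m$, and its
covolume is moderate. As $\mathcal{M}$ is connected and reductive, every
$g\Theta g^{-1}$ with $g\in\mathcal{M}$ has the same covolume. The elements of
$\bar h\Theta\bar h^{-1}$ preserve $\bar u^{-1}\Z^n$, so they are conjugates of
integer matrices by $\bar u^{-1}$. Hence $1/\rho(\bar h)$ is moderate, and so is
$1/\rho(1)$.

\subsection{A path of moderate lattices}

Write $\bar h=\exp(\zeta)s$, with $\zeta$ in the centre of $\m$ and
$s\in\mathcal{S}$. Join $1$ to $\bar h$ by a path $\exp(t\zeta)s_t$ with
$s_t\in\mathcal{S}$, and apply Lemma \ref{lem_push}. Every point $g$ of the new
path lies in $\mathcal{S}\exp(t\zeta)$ for some $t\in[0,1]$, and $1/\rho(g)$ is
moderate. We claim that $\Lambda=g\Z^n$ is moderate. \par
Let $W\neq 0$ be an $\m$-invariant subspace that is spanned by vectors of
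$\Lambda$. It is invariant under $\mathcal{M}$, so it is also spanned by vectors
of $\Z^n$. The group $\mathcal{S}$ has determinant $1$ on $W$. Hence
\begin{equation}\label{eq_interp}
\covol(\Lambda\cap W)=\covol(\Z^n\cap W)^{1-t}\covol(\bar h\Z^n\cap W)^t.
\end{equation}
It follows that $1/\covol(\Lambda\cap W)$ is moderate. \par
The lattice $g\Theta g^{-1}$ has a basis $y_1,\ldots,y_r$ of moderate norm, and
each $y_j$ maps $\Lambda$ into itself. Let $0\neq x\in\Lambda$, and let $W$ be the
$\m$-submodule generated by $x$. It is spanned by the vectors
$y_{j_1}\cdots y_{j_l}x\in\Lambda$ with $0\leq l<n$. Therefore
$$\covol(\Lambda\cap W)\leq (B_1\|x\|)^{\dim W}$$
with $B_1$ moderate. So $1/\|x\|$ is moderate. Now apply (\ref{eq_interp}) to the
coordinate subspace of a diagonal block. It shows that the part of $\Lambda$ in
this block has moderate covolume. So each of these parts is moderate, and the
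claim follows. \par
Since the kernel of $G\to\mathcal{M}$ is connected, we can lift our path to a
path in $G$ from $1$ to $h$. For every $g$ on the lifted path, the lattice
$g\Z^n$ is moderate. Indeed, its images in the quotients of the flag are the
moderate lattices just considered. We lift short bases of these images to
$g\Z^n$, and reduce each lift modulo the earlier terms of the flag.

\subsection{The factorisation}

Choose points $1=h_0,h_1,\ldots,h_k=h$ on the lifted path, so close together that
$h_jh_{j-1}^{-1}$ and its inverse have operator norm at most $2$. Write
$h_j\Z^n=b_j\Z^n$ with $b_j$ moderate, $b_0=1$ and $b_k=u^{-1}$. Then
$\gamma_j=b_j^{-1}h_j$ lies in $\GL_n(\Z)$, and $\gamma_0=1$, $\gamma_k=\gamma$.
Because $h_jv=v$ we have
$$\gamma_jv=b_j^{-1}v,\qquad
\gamma_j\gamma_{j-1}^{-1}=b_j^{-1}(h_jh_{j-1}^{-1})\,b_{j-1}.$$
The left hand sides are integral, and the right hand sides are of moderate size.
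So the algebras with tensors $\gamma_jv$ form the required chain. This proves
Theorem \ref{thmZ}.

\section{The recognition procedures}\label{sec_rec}

In this section we prove Theorem \ref{thmalg}.

\subsection{Algebras over $\Z$}

Let $B$ be as in Theorem \ref{thmZ}. Consider the graph whose vertices are the
integral tensors of height at most $B$. Join $v_1$ to $v_2$ by an edge labelled
$s$ whenever $sv_1=v_2$, where $s\in\GL_n(\Z)$ and $s^{\pm1}$ have height at most
$B$. By Theorem \ref{thmZ}, the isomorphisms from $v$ to $w$ are exactly the
products of the labels along the paths from $v$ to $w$. \par
The graph is undirected and has at most $V=(2B+1)^{n^3}$ vertices. Connectivity
can be decided in space logarithmic in the size of the graph (\cite{reingold}),
which gives the bound $2^{O(n^2)}\log H$. A shortest path has fewer than $V$
edges. The closed paths at $v$ are generated by those of length at most $2V$, as
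one sees from a spanning tree. The product along a path of this length has height
at most $(nB)^{2V}$. This proves (a).

\subsection{Nilpotent groups}

Let $\Gamma$ have Mal'cev basis $g_1,\ldots,g_n$, and set
$P(t)=\log(g_1^{t_1}\cdots g_n^{t_n})$. By the Baker-Campbell-Hausdorff formula
$P$ is a polynomial map of degree at most $n$. Its $j$-th coordinate is $t_j$
plus a polynomial in $t_1,\ldots,t_{j-1}$. So $P^{-1}$ is polynomial, of degree at
most $n^n$. Both maps can be computed in space $2^{n^{O(1)}}\log H$, and their
coefficients, over a common denominator, have at most that many digits. \par
Let $\Lambda$ be the additive group generated by $\log\Gamma=P(\Z^n)$. It is a
lattice, generated by the values of $P$ on $\{0,\ldots,n\}^n$. For a second group
$\Gamma'$ define $P'$ and $\Lambda'$ in the same way. Choose bases of the two
lattices, and let $m$ be a common denominator of the structure constants and of
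the coefficients of $P^{-1}$ and $P'^{-1}$ relative to these bases. With $m$ times
the Lie bracket, $\Lambda$ and $\Lambda'$ are algebras on $\Z^n$. Moreover,
$\log\Gamma$ is a union of cosets of $m\Lambda$, and similarly for $\Gamma'$.
\par
By the Mal'cev correspondence, the isomorphisms $\Gamma\to\Gamma'$ are the
isomorphisms $\gamma:\Lambda\to\Lambda'$ of these algebras with
$\gamma(\log g_j)\in\log\Gamma'$ and $\gamma^{-1}(\log g_j')\in\log\Gamma$ for all
$j$. This condition depends only on $\gamma$ modulo $m$. So we search the graph
above, with each vertex replaced by a pair consisting of a tensor and an element
of $\GL_n(\Z/m\Z)$. The second component records the product of the labels so
far. This proves (b).

\subsection{Algebras over $\Q$}

Fix $n$. By Theorem \ref{thmQ}, an isomorphism with $O(\log H)$ digits is a
certificate, so the problem is in NP. \par
By an {\em $S$-unit computation} we mean the following oracle call. The input is
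a Galois number field $k$ with finitely many nonzero elements. The output is a
presentation of the Galois module $U_S$ of $S$-units, with the given elements
expressed in it. Here $S$ is a finite Galois-stable set of primes that generates
the class group and contains the primes occurring in the given elements. This is
the computation by which norm equations are usually solved (\cite{simon}). \par
First we prepare a table that depends only on $n$. Let $Z$ be an irreducible
closed subvariety of the affine space of pairs $(v,w)$. Let $X$ be the variety of
isomorphisms of its generic pair. If $X$ is not empty, it is a torsor under a
group $G$, and $X/G^0$ is a disjoint union of spectra of finite extensions of
$\Q(Z)$. Over each of these fields take the fibre of $X$ over the tautological
point, and divide by the unipotent radical. This gives a torsor $Y$ under a
connected reductive group. Choose an extension as in (F1), and represent
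$\partial Y$ by a cocycle on a finite Galois extension. All of this is described
by finitely many equations. So it spreads out over a dense open subset of $Z$,
with the same properties in every fibre. We repeat this for the components of the
complement, starting with the whole space. \par
By Noetherian induction we get finitely many affine varieties $T_j$, with
quasi-finite maps to the space of pairs. Each carries a torsor $Y_j$, a Galois
covering with group $\Delta_j$, a lattice $M_j$ satisfying (\ref{eq_flasque}), and
a $2$-cocycle $b_j$ representing $\partial Y_j$. As in the proof of Theorem
\ref{thmtorsor}, rational algebras $v,w$ are isomorphic if and only if the fibre
$Y_{j,t}$ has a rational point, for some $j$ and some $t\in T_j(\Q)$ above
$(v,w)$. The procedure is now as follows.

\begin{enumerate}
\item Find the points $t\in T_j(\Q)$ above $(v,w)$. Discard those with
$Y_{j,t}(\R)=\emptyset$.
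\item For each remaining $t$ choose a point of the covering above it. Compute its
residue field $k$, its stabiliser $\Delta\subset\Delta_j$, and the specialisation
$b\in Z^2(\Delta,M_j\otimes k^*)$ of $b_j$.
\item Compute $U_S$ for the coordinates of $b$. By linear algebra over $\Z$ decide
whether $b$ is a coboundary in $M_j\otimes U_S$. Answer yes if this holds for some
$t$, and no otherwise.
\end{enumerate}

Steps 1 and 2 concern a bounded number of polynomials of bounded degree in
boundedly many variables, so they take polynomial time. The quotient $k^*/U_S$ is
the permutation module on the primes outside $S$. By (\ref{eq_flasque}) and
Shapiro's lemma, $H^1(\Delta,M_j\otimes k^*/U_S)=0$. Hence $b$ is a coboundary in
$M_j\otimes U_S$ if and only if it is one in $M_j\otimes k^*$. By Hilbert's
Theorem 90 this means that $\partial Y_{j,t}=0$. So the answer is correct by Lemma
\ref{lem_crit}, and (c) is proved.

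\section{Example}\label{sec_exa}

We show that the exponential in Theorem \ref{thmalg}(a) is needed, even for
nilpotent Lie rings of rank $6$. Let $O=\Z[\sqrt5]$ and $\eta=2+\sqrt5$, so that
$O^*=\pm\eta^\Z$. Fix $r\geq 1$ and set
$$I=\Z+5^rO,\qquad j=(5^r-1)/2,\qquad I'=\eta^jI.$$
The binomial theorem shows that the coefficient of $\sqrt5$ in $\eta^t$ has the
same $5$-adic valuation as $t$. So the units of the ring $I$ are the $\pm\eta^t$
with $5^r\mid t$. \par
Set $L=5^rO\oplus O\oplus I$ and $L'=5^rO\oplus O\oplus I'$, both with the bracket
$$[(a,b,c),(a',b',c')]=(0,0,ab'-a'b).$$
Over $\Q$ these become the algebra $L_{6,22}(5)$ of \cite{graaf}. Both $I$ and $I'$
lie between $5^rO$ and $O$. So relative to Hermite bases the structure constants
of $L$ and $L'$ are at most $H=5^{O(r)}$. The map
$(a,b,c)\mapsto(\eta^ja,b,\eta^jc)$ is an isomorphism $L\to L'$. \par
Now consider any isomorphism $L\to L'$. It induces a $\Q$-linear map of the centre
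$\Q(\sqrt5)$. Composing the bracket with a real linear form on the centre gives an
alternating form on the quotient by the centre. This is degenerate exactly for the
multiples of the two embeddings $\Q(\sqrt5)\to\R$. So the map on the centre is
multiplication by some $\alpha$, possibly preceded by conjugation. As $I$ is stable
under conjugation, we get $\alpha I=I'$. Hence $\alpha=\pm\eta^{j+5^rt}$ with
$t\in\Z$, and one of the conjugates of $\alpha$ has absolute value at least
$\eta^j$. It follows that, for large $r$, every isomorphism has height at least
$\exp(H^c)$, for an absolute constant $c>0$.

\section{Comments}\label{sec_comm}

Theorem \ref{thmtorsor} applies to more than algebras over $\Q$. By restriction of
scalars it covers algebras over all number fields of a given degree, if $H$ also
bounds a defining polynomial of the field. It covers norm equations as well. The
solutions of $N_{k/\Q}(x)=a$, for $a\neq 0$, form a coset in the regular
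representation. So if there is a solution, then there is one whose height is
polynomial in the heights of $a$ and of a defining polynomial of $k$, with an
exponent depending only on the degree. \par
The proof of Theorem \ref{thmZ} uses only that $\GL_n$ acts linearly on the
structure constants, by polynomials of bounded degree in $g$ and $g^{-1}$. So it
applies to tensors of any fixed order, and in particular to the integral
equivalence of forms of any fixed degree. \par
Some questions remain. Our proof of Theorem \ref{thmQ} gives no value for $C(n)$,
so over $\Q$ our complexity bounds are for fixed $n$ only. The procedure of
Theorem \ref{thmalg}(c) decides isomorphism, but constructing an isomorphism from
Theorem \ref{thmQ} takes time $H^{O(1)}$. In Theorem \ref{thmZ} the exponential
dependence on $n$ enters only through the two uses of (F5). We do not know whether
it can be removed; if so, isomorphism of algebras over $\Z$ could be decided in
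polynomial space.

\end{document}
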